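\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\W}{{\mathcal W}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Rig}{Rig}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Rigid Matrices are Hard to Recognize}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An invertible $n\times n$ matrix needs between $n-r$ and $(n-r)^2$ entry changes to bring its rank down to $r$. This number is its rigidity. Valiant showed that high rigidity at linear rank implies circuit lower bounds, and ways to certify it have been sought ever since.

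We prove that, over every field, it is NP-hard under randomized reductions to tell the two ends of this range apart. For every $\epsilon>0$, the reduction produces either a matrix whose rank falls to $0.71n$ after $0.29n$ changes, the least number possible, or a matrix that needs $n^{2-\epsilon}$ changes even to reach rank $(1-\epsilon)n$. Hence the rigidity of invertible matrices is hard to approximate within $n^{1-\epsilon}$, while a factor of $n$ is trivial. Also, some nearly maximally rigid matrices have no short proof of superlinear rigidity, unless the polynomial hierarchy collapses.

The proof rests on a theorem about random block-diagonal conjugates of an arbitrary matrix: a sparse change lowers their rank hardly more than a block-scalar one does. The same theorem turns any system of polynomial equations into a gap between linear and nearly quadratic rigidity. Finally, it gives matrices of rigidity $\Omega(n^2)$ at rank $n/2$ that are limits of matrices of rigidity $n/2$.
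\end{abstract}

\section{Introduction}

Valiant \cite{Val77} proposed to measure how robustly a matrix has high rank. He defined $\Rig(A,r)$ as the least number of entries of $A$ whose modification can make the rank at most $r$. For an invertible $n\times n$ matrix this number lies between $n-r$ and $(n-r)^2$, and a generic matrix attains the upper bound. If $\Rig(A,\epsilon n)\ge n^{1+\delta}$ for fixed $\epsilon,\delta>0$, then $A$ has no linear circuit of linear size and logarithmic depth. This started the search for matrices that can be \emph{proved} rigid; see \cite{Lok09} for a survey. Kumar, Lokam, Patankar and Sarma \cite{KLPS14} certified maximal rigidity for matrices of roots of unity of very large order, using a polynomial that vanishes on all less rigid matrices. Kumar and Volk \cite{KV22} later showed that, for somewhat weaker parameters, such equations exist in polynomial degree. Meanwhile the Hadamard and Fourier matrices, long thought to be rigid, turned out not to be \cite{AW17,DL20}. So it is natural to ask whether there is an efficient test, or at least a system of short certificates, that separates very rigid matrices from very non-rigid ones.

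Computing rigidity exactly is known to be NP-hard; see Mahajan and Sarma \cite{MS10}, and Gillis and Vavasis \cite{GV18} for target rank one. Its parameterized complexity is studied in \cite{FLMSZ18}. Gap results are known for the related problem of matrix completion, where the changeable positions are prescribed \cite{Pee96,CH25}. Kunisky and Yu \cite{KY26} recently proved degree lower bounds for sum-of-squares certificates of rigidity. We know of no earlier reduction that separates linear from polynomially superlinear rigidity at linear rank, which is the distinction that matters in Valiant's argument. The difficulty is that such a reduction has to manufacture rigid matrices, and has to lose their rigidity exactly when its input has a solution.

In this paper, we give such a reduction, with nearly the largest gap possible. From a graph with $N$ vertices and independence number $\alpha$ we build, in randomized polynomial time, an invertible matrix whose rigidity jumps at rank $(1-\alpha/N)n$. Above that rank the rigidity is exactly $n-r$. Slightly below it, the rigidity is at least $n^{2-\epsilon}$ (Theorem~\ref{thm:graph}). Known hardness results for independent sets then show that, over every field, it is NP-hard under randomized reductions to distinguish
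\[
\Rig(A,\,0.71n)=0.29n \qquad\text{from}\qquad \Rig(A,\,(1-\epsilon)n)\ge n^{2-\epsilon}
\]
(Theorem~\ref{thm:hard}). In particular, no proof system has short proofs for all matrices of the second kind, unless the polynomial hierarchy collapses.

Our main tool is Theorem~\ref{thm:lift}. Take any matrix $M$, split its index set into $b$ blocks, and conjugate $M$ by a random block-diagonal matrix. Matrices that are scalar on each block commute with the conjugation, so subtracting them remains a cheap way to lower the rank. The theorem says that there is essentially no other: $k$ arbitrary changes beat the best block-scalar change by at most $O(b\sqrt{k+n}\log n)$ in rank. Thus a question about all sparse changes, over all extension fields, reduces to a question about $b$ scalars.

The proof has two steps. The first is a parameter count in the tradition of \cite{Val77,PR94}, applied to the usual tangent equations of a determinantal variety (compare \cite{GHIL16}). The second step is the new one. It rounds an arbitrary sparse change to a block-scalar one, a block at a time, keeping most of either the left or the right kernel. For a single block, and a change fixed before the conjugation, the role of scalars is classical \cite{Sil88}. The idea of using an incompressible random object to make the negative instances of a reduction hard is familiar from circuit minimization \cite{ILO20,Hir22}.

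We next apply the same tool to two structural questions. Babai and Kivva \cite{BK21} discovered that rigidity depends on the field in which the changes are made. We show that this dependence can be as complicated as the solvability of an arbitrary polynomial system, with a nearly quadratic gap (Theorem~\ref{thm:systems}). It was observed in \cite{KLPS14} that rigidity is not semicontinuous, and further examples appear in \cite{TTV19}. We show that at rank $n/2$ it can jump from the smallest possible value to within a constant factor of the largest (Theorem~\ref{thm:limit}).

We do not construct explicit rigid matrices. Our reductions are randomized, and a deterministic version of Theorem~\ref{thm:graph}, run on complete graphs, would solve Valiant's problem.

Section~\ref{sec:prelim} fixes notation and proves a counting lemma. Section~\ref{sec:conj} proves the theorem on random conjugates. The reductions are in Section~\ref{sec:red}, and the failure of semicontinuity is in Section~\ref{sec:top}.

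\section{Preliminaries}
\label{sec:prelim}

\subsection{Definitions and Notations}

Throughout, $F$ is a field and $E$ is an extension of $F$, possibly $F$ itself. We write $M_n(F)$ for the $n\times n$ matrices over $F$, and $\supp(S)$ for the set of nonzero positions of $S$.

\begin{definition}
For $A\in M_n(F)$ and a real number $r$, let
\[
\Rig(A,r,E):=\min\{|\supp(S)| : S\in M_n(E),\ \rank(A-S)\le r\}.
\]
The minimum of the empty set is $\infty$.
\end{definition}

For $T\subseteq[n]$, let $\iota_T$ consist of the columns of the $n\times n$ identity matrix indexed by $T$. If $X$ has $n$ rows, $X_T:=\iota_T^{\top}X$ consists of its rows in $T$. If $X$ is square, $X[T]$ is its principal submatrix on $T$.

Suppose that $[n]$ is partitioned into nonempty \emph{blocks} $B_1,\dots,B_b$. We abbreviate $\iota_{B_j}$ to $\iota_j$. For $\lambda\in E^b$, let $D(\lambda)$ be the diagonal matrix with entry $\lambda_j$ at each index in $B_j$. For $M\in M_n(F)$, put
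\[
\rho(M,E):=\min_{\lambda\in E^b}\rank\bigl(M-D(\lambda)\bigr).
\]

\subsection{Zero Patterns and Linear Systems with Parameters}

The zero pattern of a list of polynomials at a point records which of them vanish there.

\begin{theorem}[R\'onyai, Babai and Ganapathy \cite{RBG01}]
\label{thm:rbg}
Over any field, a list of polynomials in $d$ variables whose degrees sum to at most $\Delta$ has at most $\binom{\Delta+d}{d}\le(\Delta+1)^d$ zero patterns.
\end{theorem}

\begin{lemma}
\label{lem:ranks}
Let $M_1(z),\dots,M_h(z)$ be matrices with at most $w$ rows, whose entries are polynomials over $F$ of degree at most $2$ in $z=(z_1,\dots,z_d)$. As $z$ ranges over all extensions of $F$, the vector $(\rank M_i(z))_{i\le h}$ takes at most $(2hw^2+1)^d$ values.
\end{lemma}

\begin{proof}
Prescribing the ranks amounts to equations and inequations over $F$. By the Nullstellensatz, it suffices to consider $z\in\overline F^{\,d}$. For $i\le h$ and $1\le a\le w$, form $\det(UM_i(z)V)$, where $U$ has $a$ rows, $V$ has $a$ columns, and both are filled with new indeterminates. At a point of $\overline F^{\,d}$, this determinant is nonzero exactly when $\rank M_i(z)\ge a$. These are $hw$ polynomials in $z$, of degree at most $2w$, over a rational function field. Theorem~\ref{thm:rbg} gives the bound.
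\end{proof}

Now consider a system of at most $w$ linear equations
\[
B(z)\,\xi+C(z)\,y=u(z)
\]
in unknowns $\xi$ and $y=(y_1,\dots,y_N)$, where $N\le w$. The entries of $B$, $C$ and $u$ are again polynomials over $F$ of degree at most $2$ in $d$ parameters $z$. For $z\in E^d$, let $\mathcal A_z\subseteq E^N$ be the set of $y$ for which a solution $\xi$ exists. It is empty or an affine subspace. Call $y\in F^N$ \emph{$g$-exceptional} if it lies in some $\mathcal A_z$, over some extension $E$, of codimension at least $g$.

\begin{lemma}
\label{lem:count}
Let $\Omega\subseteq F$ be finite with $|\Omega|\ge2$, and let $g$ be a positive integer. The fraction of $g$-exceptional points in $\Omega^N$ is at most $(20w^6|\Omega|)^d\,|\Omega|^{-g}$.
\end{lemma}

\begin{proof}
We may assume $g\le N$. Let $C_1,\dots,C_N$ be the columns of $C$. The codimension of a nonempty $\mathcal A_z$ is $\rank[B\,|\,C]-\rank B$. This is the number of indices $i$ for which $C_i$ is outside the span of $B,C_1,\dots,C_{i-1}$. When there are at least $g$ such indices, let $I(z)$ be the set of the first $g$. It is determined by the ranks of $N+1$ matrices, so by Lemma~\ref{lem:ranks} it takes at most $(5w^3)^d$ values.

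Fix a value $I$, and fix $y_l\in\Omega$ for all $l\notin I$. Suppose that $y\in\mathcal A_z\cap\Omega^N$ and $I(z)=I$. The columns $C_i$ with $i\in I$ are independent modulo the columns of $B$. So, for $i\in I$ and $\omega\in\Omega$, we have $y_i=\omega$ if and only if
\[
u-\sum_{l\notin I}y_lC_l-\omega C_i\ \in\ \operatorname{span}\bigl(B,\ C_l : l\in I\setminus\{i\}\bigr).
\]
Hence $(y_i)_{i\in I}$ is determined by the ranks at $z$ of $g(|\Omega|+1)$ fixed matrices. By Lemma~\ref{lem:ranks} it takes at most $(4w^3|\Omega|)^d$ values. Multiplying the two bounds by the $|\Omega|^{N-g}$ choices of the other coordinates proves the lemma.
\end{proof}

\section{Use of Random Conjugation}
\label{sec:conj}

\subsection{Block Conjugates and their Rigidity}

Fix $M\in M_n(F)$, a partition of $[n]$ into $b$ blocks, and a finite set $\Omega\subseteq F$ with $|\Omega|\ge 2$. Put
\[
\ell:=1+\frac{\log n}{\log|\Omega|},\qquad\text{so that}\qquad |\Omega|^{\ell}=n\,|\Omega|.
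\]
Let $G=\diag(G_1,\dots,G_b)$ be block-diagonal, with each $G_j$ chosen independently and uniformly among the invertible $B_j\times B_j$ matrices with entries in $\Omega$. We call $A:=GMG^{-1}$ a \emph{random block conjugate} of $M$. Since $G$ commutes with $D(\lambda)$, we always have $\rank(A-D(\lambda))=\rank(M-D(\lambda))$. Therefore
\begin{equation}
\label{eq:easy}
\Rig\bigl(A,\rho(M,E),E\bigr)\le n .
\end{equation}
The next theorem says that many more changes do little better.

\begin{theorem}
\label{thm:lift}
With probability at least $1-2^{-n}$, a random block conjugate $A$ of $M$ has the following property. For every extension $E$ of $F$ and every $S\in M_n(E)$,
\[
\rank(A-S)\ \ge\ \rho(M,E)-200\,b\,\ell\,\sqrt{|\supp(S)|+n}.
\]
\end{theorem}

The proof occupies the rest of this section. We work with
\[
L(S):=GM-SG=(A-S)G,
\]
which has the same rank as $A-S$ and is \emph{linear} in $G$.

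\subsection{A First-Order Property of Random Conjugations}

\begin{definition}
Let $t$ be an integer with $\sqrt n\le t\le n$. A \emph{$t$-probe} over $E$ consists of
\begin{enumerate}
\item a matrix $S\in M_n(E)$ with at most $t^2$ nonzero entries,
\item a set $T$ of $t$ indices, contained in one block $B_j$, and
\item an $n\times t$ matrix $X$ over $E$ with $L(S)X=0$.
\end{enumerate}
Let the rows of $K$ be a basis of the left kernel of $L(S)$. The \emph{response} of the probe is the linear map on $B_j\times T$ matrices given by
\[
\varphi(Y):=K\iota_j\,Y\,(MX)_T-KS\iota_j\,Y\,X_T .
\]
We call $G$ \emph{general} if, for every such $t$, the response of every $t$-probe over every extension of $F$ has rank less than $50\ell t^2$.
\end{definition}

The response is the change in $KL(S)X$ when $Y$ is added to the $B_j\times T$ submatrix of $G$. If it has large rank, then the probe imposes more conditions on $G$ than it has parameters.

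\begin{proposition}
\label{prop:general}
The matrix $G$ is general with probability at least $1-2^{-n}$.
\end{proposition}

\begin{proof}
For now, let all entries of the diagonal blocks of $G$ be independent and uniform in $\Omega$, without requiring invertibility. Fix $t$, a set $T\subseteq B_j$ of size $t$, and a set $\sigma$ of $t^2$ positions. Write
\[
G=G^\circ+\iota_jY\iota_T^\top,
\]
where $Y$ is the $B_j\times T$ submatrix of $G$, and condition on $G^\circ$.

Let the parameters $z$ be the entries of a matrix $S$ supported in $\sigma$, together with the entries of two $T\times[t]$ matrices $Z_0,Z_1$. There are $d=3t^2$ of them. Consider the following linear system in the unknowns $(X,Y)$:
\begin{equation}
\label{eq:system}
(G^\circ M-SG^\circ)X+\iota_jYZ_1-S\iota_jYZ_0=0,\qquad X_T=Z_0,\qquad (MX)_T=Z_1 .
\end{equation}
It has at most $w:=3n^2$ equations, and its coefficients have degree at most $2$ in $z$.

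Put $g:=\lceil50\ell t^2\rceil$. Suppose that $G$ has a probe $(S,T,X)$ with $\supp(S)\subseteq\sigma$ whose response has rank at least $g$. We claim that $Y$ is $g$-exceptional for \eqref{eq:system}, with $X$ in the role of $\xi$. Take $Z_0=X_T$ and $Z_1=(MX)_T$. Then the first equation reads $L(S)X=0$, so $Y\in\mathcal A_z$. Now let $(X',Y')$ solve the associated homogeneous system. Since $X'_T=0$ and $(MX')_T=0$, we have $(G^\circ M-SG^\circ)X'=L(S)X'$. Multiplying the first equation by $K$ gives $\varphi(Y')=0$. So the direction space of $\mathcal A_z$ lies in $\ker\varphi$, which proves the claim.

By Lemma~\ref{lem:count}, this event has probability at most
\[
(2^{14}n^{12}|\Omega|)^{3t^2}\,(n|\Omega|)^{-50t^2}.
\]
There are at most $2^n\le2^{t^2}$ choices of $T$ and at most $n^{2t^2}$ choices of $\sigma$. The total for a given $t$ is therefore at most
\[
\left(\frac{2^{43}n^{38}|\Omega|^3}{n^{50}|\Omega|^{50}}\right)^{t^2}\le 2^{-4t^2}\le2^{-4n}.
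\]
Summing over $t$, we see that $G$ fails to be general with probability at most $2^{-3n}$.

Finally, a subspace of codimension $i$ contains a random vector with entries in $\Omega$ with probability at most $2^{-i}$. So each block is invertible with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. Conditioning on the invertibility of all blocks multiplies the failure probability by at most $4^b\le4^n$.
\end{proof}

\subsection{Rounding a Sparse Matrix to a Block-Scalar Matrix}

In the next two lemmas, $G$ is general, $\sqrt n\le t\le n$, and $S\in M_n(E)$ has at most $t^2$ nonzero entries. Each proof shows that most of the left kernel, or most of the right kernel, survives a modification of $S$. Since the matrices are square, either is enough to bound the rank.

\begin{lemma}
\label{lem:columns}
For each $j$ there is a $\lambda\in E$ with the following property. If $S'$ is obtained from $S$ by replacing the columns in $B_j$ with those of $\lambda I$, then
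\[
\rank L(S')\le\rank L(S)+50\ell t.
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the right kernel of $L(S)$.

Suppose first that $x\mapsto x_{B_j}$ has rank at most $2t-2$ on $\mathcal N$. If $x_{B_j}=0$, then $(Gx)_{B_j}=0$, and hence $S'Gx=SGx$ for any choice of $\lambda$. So a subspace of codimension at most $2t-2$ in $\mathcal N$ lies in the kernel of $L(S')$, and we are done.

Otherwise we choose indices $v_1,\dots,v_t\in B_j$ and vectors $x^1,\dots,x^t\in\mathcal N$ in turn, so that
\[
(x^i)_{v_i}=1,\qquad (x^i)_{v_l}=(Mx^i)_{v_l}=0\quad\text{for all } l<i .
\]
This is possible because the vanishing conditions cut out a subspace of codimension at most $2t-2$ in $\mathcal N$, on which $x\mapsto x_{B_j}$ is still nonzero. The $v_i$ are distinct. Let $T=\{v_1,\dots,v_t\}$, let $X$ have columns $x^1,\dots,x^t$, and put $\mu_i:=(Mx^i)_{v_i}\in E$.

Both $X_T$ and $(MX)_T$ are lower triangular, with diagonal entries $1$ and $\mu_i$ respectively. Let $y_l$ denote the column of $Y$ indexed by $v_l$. The $i$-th column of $\varphi(Y)$ is then
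\[
K(\mu_iI-S)\iota_j\,y_i+(\text{terms involving only } y_l \text{ with } l>i).
\]
Thus $\varphi$ is block triangular, and
\[
\sum_{i=1}^t\rank\bigl(K(\mu_iI-S)\iota_j\bigr)\le\rank\varphi<50\ell t^2 .
\]
Choose $\lambda$ among the $\mu_i$ so that $K(\lambda I-S)\iota_j$ has rank less than $50\ell t$. The vectors $\kappa$ in the left kernel of $L(S)$ with $\kappa(\lambda I-S)\iota_j=0$ form a subspace of codimension less than $50\ell t$. They satisfy $\kappa S'=\kappa S$, and so $\kappa L(S')=0$.
\end{proof}

\begin{lemma}
\label{lem:rows}
Suppose that the columns of $S$ in $B_j$ are those of $\lambda I$. If $S'$ is obtained from $S$ by replacing the rows in $B_j$ with those of $\lambda I$, then
\[
\rank L(S')\le\rank L(S)+50\ell t.
\]
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the right kernel of $L(S)$, and let $f(x):=((M-\lambda I)x)_{B_j}$. The rows of $L(S')x$ in $B_j$ equal $G_jf(x)$, and the other rows equal those of $L(S)x$. So $\mathcal N\cap\ker f$ lies in the kernel of $L(S')$. We are done if $f$ has rank less than $t$ on $\mathcal N$.

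Otherwise, choose a set $T\subseteq B_j$ of size $t$ and a matrix $X$ with $t$ columns in $\mathcal N$ such that $((M-\lambda I)X)_T$ is invertible. Since $S\iota_j=\lambda\iota_j$, the response of this probe is
\[
\varphi(Y)=K\iota_j\,Y\,((M-\lambda I)X)_T .
\]
Its rank is $t\cdot\rank(K\iota_j)$, so $\rank(K\iota_j)<50\ell t$. The vectors $\kappa$ in the left kernel of $L(S)$ with $\kappa\iota_j=0$ therefore form a subspace of codimension less than $50\ell t$. They satisfy $\kappa S'=\kappa S$, and so $\kappa L(S')=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
By Proposition~\ref{prop:general}, we may assume that $G$ is general. Let $k=|\supp(S)|$ and $t=\lceil\sqrt{k+n}\,\rceil\le2\sqrt{k+n}$. If $t>n$, the asserted lower bound is negative and there is nothing to prove.

Otherwise, for $j=1,\dots,b$ in turn, apply Lemma~\ref{lem:columns} and then Lemma~\ref{lem:rows} to the block $B_j$. No step creates a nonzero off-diagonal entry. So every intermediate matrix has at most $k+n\le t^2$ nonzero entries, and the lemmas remain applicable. For the same reason, a block that has been treated is not disturbed later. After $2b$ steps we reach a matrix $D(\lambda)$ with $\lambda\in E^b$. Since $L(D(\lambda))=G(M-D(\lambda))$, we get
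\[
\rho(M,E)\le\rank L(D(\lambda))\le\rank L(S)+100\,b\ell t\le\rank(A-S)+200\,b\ell\sqrt{k+n}.\qedhere
\]
\end{proof}

\begin{remark}
\label{rem:sample}
Take $\Omega=\{0,1\}$, so that $\ell=1+\log_2n$. We can sample $G$ in polynomial time by drawing each block until it is invertible, and using the identity if $10n$ attempts fail. This adds at most $2^{-n}$ to the failure probability. Over $\Q$, the bit length of $A$ is polynomial in that of $M$.
\end{remark}

\section{Reductions to Rigidity}
\label{sec:red}

It remains to design matrices $M$ for which $\rho(M,E)$ answers a hard question.

\subsection{Reduction from Independent Set}

We write $\alpha(H)$ for the largest size of an independent set in a graph $H$.

\begin{theorem}
\label{thm:graph}
Fix a prime field $F$ and $0<\epsilon\le1/2$. There is a randomized polynomial-time algorithm that maps a graph $H$ on $N$ vertices to an invertible matrix $A\in M_n(F)$, where $n$ is a multiple of $100N$. With $r_H:=(1-\alpha(H)/N)\,n$, it has the following properties.
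\begin{enumerate}
\item Always, $\Rig(A,r,E)=n-r$ for all integers $r$ with $r_H\le r\le n$ and all extensions $E$ of $F$.
\item With probability at least $0.99$, $\Rig(A,r_H-\epsilon n,E)\ge n^{2-\epsilon}$ for all extensions $E$ of $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be the vertex set, and put $d=2N+10$ and $s=Nd$. For each ordered pair $(u,v)$ of adjacent vertices, choose $p_{uv}\in F[x]$ independently and uniformly among the $2^d$ polynomials of degree less than $d$ with coefficients in $\{0,1\}$. For all other pairs, including $u=v$, let $p_{uv}=0$. Define the $V\times V$ matrix
\[
R(x):=x^s\,\bigl(p_{uv}(x)\bigr)_{u,v\in V}.
\]
Let $c$ be the least multiple of $100$ that exceeds both $N^{\lceil3/\epsilon\rceil}$ and a sufficiently large constant depending on $\epsilon$. Put $n=Nc$, and let $J$ be the nilpotent Jordan block of size $c$. Substituting $J$ for $x$ gives a nilpotent $n\times n$ matrix $R(J)$. We set
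\[
M:=(I+R(J))^{-1},
\]
with blocks $\{v\}\times[c]$ for $v\in V$. The output $A$ is a random block conjugate of $M$ with $\Omega=\{0,1\}$.

To prove (1), let $U$ be a maximum independent set. The matrix $A^{-1}=I+GR(J)G^{-1}$ has the identity as its principal submatrix on $U\times[c]$, a set of $n-r_H$ indices. Choose $n-r$ of these indices, and let $\Pi$ be the diagonal projection onto them. Then $\Pi A^{-1}\Pi=\Pi$, so
\[
\Pi A^{-1}(A-\Pi)=0 .
\]
Hence $\rank(A-\Pi)\le r$. No fewer than $n-r$ changes can suffice, because $A$ is invertible and each change lowers the rank by at most one.

Part (2) follows from a claim that we prove below.

\begin{claim}
\label{claim:rho}
With probability at least $1-2^{-10}$, we have $\rho(M,E)\ge r_H-24N^3$ for all extensions $E$ of $F$.
\end{claim}

Assume that the conclusions of the claim and of Theorem~\ref{thm:lift} both hold, which happens with probability at least $0.99$. We have $N\le n^{\epsilon/3}$, and so $24N^3\le\epsilon n/2$ for large $c$. If $S$ has $k$ nonzero entries and $\rank(A-S)\le r_H-\epsilon n$, then $200N\ell\sqrt{k+n}\ge\epsilon n/2$. Therefore, again for large $c$,
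\[
k\ \ge\ \left(\frac{\epsilon n}{400N\ell}\right)^2-n\ \ge\ n^{2-\epsilon}.
\]

\medskip\noindent\textbf{Proof of Claim~\ref{claim:rho}.}
For each $Z\subseteq V$, fix a maximal matching in the subgraph induced on $Z$, and let $Z'$ be the set of matched vertices. The set $Z\setminus Z'$ is independent, so it has at most $\alpha(H)$ elements. Consider
\[
q_Z:=\det\bigl(p_{uv}\bigr)_{u,v\in Z'},
\]
with the empty determinant equal to $1$. As a polynomial in the $p_{uv}$, it has degree at most $N$. It is nonzero, since the matching contributes the monomial $\prod p_{uv}p_{vu}$. By the Schwartz--Zippel lemma over $F(x)$ and a union bound, all the $q_Z(x)$ are nonzero except with probability $2^NN2^{-d}\le2^{-10}$. Assume that they are. Each has degree less than $s$.

Let $\lambda\in E^V$ and $\Lambda=\diag(\lambda)$. We have
\[
M-D(\lambda)=M\cdot Q(J),\qquad\text{where}\qquad Q(x):=I-\Lambda-R(x)\Lambda .
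\]
Let $Z=\{v:\lambda_v=1\}$ and $W=(V\setminus Z)\cup Z'$, so that $|W|\ge N-\alpha(H)$. Expanding by columns,
\[
\det Q[W]=\sum_{Y\subseteq W}\ \prod_{v\in W\setminus Y}(1-\lambda_v)\ \prod_{v\in Y}(-\lambda_v)\ \det R[Y].
\]
Only sets $Y\supseteq Z'$ contribute. The term $Y=Z'$ is a nonzero scalar multiple of $x^{s|Z'|}q_Z(x)$, which has degree less than $s(|Z'|+1)$. Every other term is divisible by $x^{s(|Z'|+1)}$. So $\det Q[W]$ is nonzero, and its order of vanishing at $x=0$ is less than $s(N+1)\le24N^3$.

The matrix $Q[W](J)$ represents the action of $Q[W]$ on $(E[x]/x^c)^W$. By the Smith normal form, the dimension of its kernel is at most this order of vanishing. Thus
\[
\rank(M-D(\lambda))=\rank Q(J)\ge c|W|-24N^3\ge r_H-24N^3 .
\]
This proves the claim, and with it the theorem.
\end{proof}

We combine this with the following consequence of the 2-to-2 Games Theorem.

\begin{theorem}[Khot, Minzer and Safra \cite{KMS17,KMS23}, with \cite{DKKMS18}]
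\label{thm:kms}
For every $\beta<1-1/\sqrt2$ and every $\delta>0$, it is NP-hard to distinguish $N$-vertex graphs with $\alpha(H)\ge\beta N$ from those with $\alpha(H)\le\delta N$.
\end{theorem}

\begin{theorem}
\label{thm:hard}
Let $E$ be any field, and let $0<\epsilon\le1/4$. Given an invertible $n\times n$ matrix $A$ over the prime field of $E$, it is NP-hard under randomized polynomial-time reductions to distinguish
\[
\Rig(A,\,0.71n,\,E)=0.29n\qquad\text{from}\qquad\Rig(A,\,(1-\epsilon)n,\,E)\ge n^{2-\epsilon}.
\]
The reduction maps satisfiable formulas to the first case always, and unsatisfiable formulas to the second case with probability at least $0.99$.
\end{theorem}

\begin{proof}
Use Theorem~\ref{thm:kms} with $\beta=0.29$ and $\delta=\epsilon/2$, followed by Theorem~\ref{thm:graph} with $\epsilon/2$ in place of $\epsilon$. In the first case $r_H\le0.71n$. In the second case $r_H-\epsilon n/2\ge(1-\epsilon)n$.
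\end{proof}

\begin{corollary}
Let $E$ be any field and let $0<\epsilon\le 1/4$.
\begin{enumerate}
\item Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm approximates $\Rig(A,r,E)$ within a factor $n^{1-\epsilon}$, even for invertible $A$.
\item Unless the polynomial hierarchy collapses, there is no sound polynomial-time proof system for the statement $\Rig(A,0.71n,E)>n$ in which every $A$ with $\Rig(A,(1-\epsilon)n,E)\ge n^{2-\epsilon}$ has a proof of polynomial length.
\end{enumerate}
\end{corollary}

\begin{proof}
An algorithm as in (1), run with $r=0.71n$, would separate the two cases of Theorem~\ref{thm:hard}. A proof system as in (2) would give an Arthur--Merlin protocol for unsatisfiability: Arthur runs the reduction and Merlin supplies the proof. Then $\mathrm{coNP}\subseteq\mathrm{AM}$, and the hierarchy collapses \cite{BHZ87}.
\end{proof}

For invertible matrices the exponent in (1) is optimal, since the answer $(n-r)^2$ is always within a factor $n-r$ of the truth.

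\begin{remark}
The constant $0.71$ comes only from Theorem~\ref{thm:kms}. Under the Unique Games Conjecture that theorem holds for every $\beta<1/2$ \cite{KR08}. Theorem~\ref{thm:graph} then gives hardness with ranks $(1/2+\epsilon)n$ and $(1-\epsilon)n$. A recent preprint \cite{OAI26} establishes the corresponding factor-two hardness of vertex cover without the conjecture. Adding isolated vertices to $H$ scales both ranks down by any fixed factor, so the hardness also holds at arbitrarily small linear rank.
\end{remark}

\subsection{Reduction from Polynomial Equations}

A \emph{product system} $\Phi$ over $F$ is a list of $e$ equations $f_if_i'=f_i''$, where $f_i,f_i',f_i''$ are affine forms in $x_1,\dots,x_v$. We assume that $v\ge1$ and that every variable occurs. The \emph{size} $m$ of $\Phi$ is the larger of $2e$ and the total number of occurrences of variables. By introducing a variable for each intermediate result, any polynomial system can be put in this form in polynomial time, without changing the fields in which it is solvable. Expressing solvability by a rank condition is standard \cite{BFS99}. Theorem~\ref{thm:lift} lets us keep that condition when the changeable positions are no longer prescribed.

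\begin{theorem}
\label{thm:systems}
Let $\Phi$ be a product system of size $m$ with $e$ equations, let $c\ge1$, and put $n=(4m+2e)c$. One can construct in polynomial time a matrix $M\in M_n(F)$ and a partition of $[n]$ with the following property. With probability at least $1-2^{-n}$, a random block conjugate $A$ of $M$ satisfies, for every extension $E$ of $F$,
\begin{align*}
\Rig(A,n/2,E)&\le n &&\text{if $\Phi$ has a solution in $E$,}\\
\Rig(A,n/2,E)&\ge\left(\frac{n}{2000\,m^2\ell}\right)^2-n &&\text{otherwise.}
\end{align*}
\end{theorem}

\begin{proof}
Let $W(x)$ be the direct sum of the $e$ matrices
\[
\begin{bmatrix}f_i&f_i''\\1&f_i'\end{bmatrix}.
\]
Its rank is $e$ plus the number of equations that $x$ violates. Write $W(x)=W_0+P\Delta(x)Q$, where $W_0,P,Q$ are constant and $\Delta(x)$ is an $m\times m$ diagonal matrix with one entry $x_i$ for each occurrence of $x_i$. If there are fewer than $m$ occurrences, add copies of $x_1$ with zero columns in $P$. Put
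\[
N(x):=\begin{bmatrix}-\Delta(x)&I&0\\I&0&-Q\\0&P&W_0\end{bmatrix}
=\begin{bmatrix}-\Delta(x)&N_{12}\\N_{21}&N_{22}\end{bmatrix},
\]
where $N_{22}$ is square of size $m+2e$. The leading $2m\times2m$ block of $N(x)$ is invertible, and its Schur complement is $W(x)$. So $\rank N(x)=2m+\rank W(x)$.

Now form the square matrix
\[
M_1:=\begin{bmatrix}0&N_{21}&N_{22}\\0&0&N_{12}\\0&0&0\end{bmatrix},
\]
whose diagonal blocks have sizes $m+2e$, $m$ and $m+2e$. Since $m\ge2e$, we can pad it with zero rows and columns to size $4m+2e$. For $1\le i\le v$, let $B_i$ consist of the middle indices at which $\Delta(x)$ has the entry $x_i$. Let $B_0$ consist of all remaining indices.

For every $\lambda$, the matrix $M_1-D(\lambda)$ contains $N(\lambda_1,\dots,\lambda_v)$ as a submatrix, up to the order of the rows. When $\lambda_0=0$, it has no other nonzero entries. Hence $\rho(M_1,E)=2m+e+u$, where $u$ is the least number of equations violated by a point of $E^v$.

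Take $M=M_1\otimes I_c$, with blocks $B_i\times[c]$. Then $\rho(M,E)=n/2+cu$. If $u=0$, apply \eqref{eq:easy}. If $u\ge1$, Theorem~\ref{thm:lift} shows that reaching rank $n/2$ with $k$ changes requires $200\,b\ell\sqrt{k+n}\ge c$. Since $b=v+1\le2m$ and $c\ge n/(5m)$, the bound follows.
\end{proof}

Take $F=\Q$, $\Omega=\{0,1\}$, and $c$ a large enough polynomial in $m$. The gap is then $n$ versus $n^{2-\epsilon}$. So approximating rigidity over $\R$ within $n^{1-\epsilon}$ is as hard as the existential theory of the reals, under randomized reductions. Over $\Q$, any algorithm for this approximation problem, however slow, would decide whether a polynomial system has a rational solution: run it on all the finitely many choices of $G$ and take the majority answer.

\section{Topology of Rigidity}
\label{sec:top}

Following \cite{KLPS14}, let $\W(n,r,\le k)$ be the Zariski closure of the set of complex matrices of rigidity at most $k$ for target rank $r$. The elimination method proves that $A$ is rigid by placing it outside this closure. The examples in \cite{KLPS14} show that the closure contains matrices of larger rigidity. At rank one the rigidity can jump from $1$ to $n-1$, and for $3\times3$ matrices it can jump from $3$ to the maximum value $4$. At linear rank, the jump can cover the whole range up to a constant factor.

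\begin{theorem}
\label{thm:limit}
For every even $n$ there is an invertible matrix $A\in M_n(\Q)$ such that
\begin{enumerate}
\item $\Rig(A,r,\C)\ge\bigl((n-1-r)/800\bigr)^2-n$ for all $0\le r\le n-1$, and
\item $A$ is a limit of rational matrices $A_\delta$ with $\Rig(A_\delta,n/2,\Q)=n/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $C$ be the cyclic shift matrix of size $n/2$. Its eigenspaces are one-dimensional. Take
\[
M=\begin{bmatrix}0&I\\C&0\end{bmatrix},
\]
with two blocks of size $n/2$. By a Schur complement,
\[
\rank(M-D(\lambda))=n/2+\rank(C-\lambda_1\lambda_2I)\ge n-1 .
\]
Apply Theorem~\ref{thm:lift} with $\Omega=\{1,\dots,n\}$, so that $b=\ell=2$. This gives a block conjugate $A$ that satisfies (1).

The matrix $A$ has zero diagonal blocks. Let $P$ and $Q$ be its upper and lower off-diagonal blocks, which are invertible. For rational $\delta\ne0$, put
\[
A_\delta:=\begin{bmatrix}0&P\\Q&\delta QP\end{bmatrix}.
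\]
Then $A_\delta\to A$ as $\delta\to0$. Changing $n/2$ diagonal entries of $A_\delta$ gives
\[
\begin{bmatrix}\delta^{-1}I&P\\Q&\delta QP\end{bmatrix}
=\begin{bmatrix}\delta^{-1}I\\Q\end{bmatrix}\begin{bmatrix}I&\delta P\end{bmatrix},
\]
which has rank $n/2$. Fewer changes cannot suffice, because $A_\delta$ is invertible.
\end{proof}

This matrix has rigidity $\Omega(n^2)$ at rank $n/2$, and even at rank $0.99n$. Yet it lies in $\W(n,n/2,\le n/2)$. So at rank $n/2$, no equation for the non-rigid matrices can prove more about $A$ than the trivial bound that follows from its invertibility.

\section{Conclusions and Further Research}

We have shown that a random block conjugation leaves block-scalar changes as essentially the only cheap way to lower the rank of a matrix. As a result, telling minimal rigidity from nearly maximal rigidity is NP-hard under randomized reductions, and nearly maximal rigidity does not always have short certificates unless the polynomial hierarchy collapses. These are worst-case statements. They do not rule out a proof of rigidity for a particular explicit family.

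The two target ranks in our reductions differ by a factor less than two. It would be interesting to know whether the problem remains NP-hard when their ratio is an arbitrarily large constant. This would match Valiant's criterion, in which the non-rigid side has rank $o(n)$.

Our negative instances have rigidity $n^{2-\epsilon}$, and the number of blocks prevents the argument from reaching $\Omega(n^2)$. We do not know whether that stronger gap is NP-hard. We also leave open the analogue of Theorem~\ref{thm:hard} for the closures $\W(n,r,\le k)$. By Theorem~\ref{thm:limit}, the conclusion of Theorem~\ref{thm:lift} does not extend to these closures as it stands.

Finally, derandomizing Theorem~\ref{thm:graph} would give explicit rigid matrices. One may ask for the converse: can an arbitrary rigid matrix take the place of the random conjugation?

\end{document}
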